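\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\renewcommand\labelenumi{\textup{(\roman{enumi})}}

\DeclareMathOperator\ad{ad}
\DeclareMathOperator\height{ht}
\DeclareMathOperator\Pol{Pol}
\DeclareMathOperator\supp{supp}
\newcommand\fa{\mathfrak a}
\newcommand\fb{\mathfrak b}
\newcommand\fc{\mathfrak c}
\newcommand\fg{\mathfrak g}
\newcommand\fh{\mathfrak h}
\newcommand\fm{\mathfrak m}
\newcommand\fn{\mathfrak n}
\newcommand\fu{\mathfrak u}
\newcommand\gbar{\overline{\mathfrak g}}
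\newcommand\hbarr{\overline{\mathfrak h}}
\newcommand\X{\mathscr X}

\begin{document}
\title{On the conjugacy theorems for Kac--Moody algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Peterson and Kac proved that the split Cartan subalgebras of a symmetrizable
Kac--Moody algebra are conjugate, so that the algebra determines its Cartan
matrix. We remove the symmetrizability assumption from these theorems, and
from the description of flag varieties by quadratic equations on which they
rest. The proof attaches a polytope to each vector of an irreducible
integrable highest weight module, by means of a coproduct twisted along an
infinite covering of the Dynkin diagram, and examines the lowest vertex of
this polytope.
\end{abstract}

\section{Introduction}
\label{se:Intro}
Let $A$ be a generalized Cartan matrix and let $\fg$ be the Kac--Moody
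algebra that it defines over a field $k$ of characteristic zero. By
construction $\fg$ comes with a Cartan subalgebra $\fh$, and the roots, the
Weyl group and the Kac--Moody group $G$ are all defined with reference to
$\fh$. One wants to know that these objects, and the matrix $A$ itself,
depend only on the Lie algebra. In finite dimension this follows from
Chevalley's conjugacy theorem.

Peterson and Kac settled the question in 1983 for symmetrizable
matrices~\cite{PetersonKac}; accounts are given in \cite{Kumar}, chapter~X
and \cite{MoodyPianzola}, chapter~7. Their starting point extends a theorem
of Kostant. Let $L(\lambda)$ be the irreducible module with dominant highest
weight $\lambda$ and highest weight vector $v_\lambda$. A vector $v$ is then
conjugate under $G$ to a multiple of $v_\lambda$ if and only if $v\otimes v$
lies in the submodule generated by $v_\lambda\otimes v_\lambda$. These
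quadratic conditions, the Pl\"ucker relations, describe the flag variety in
terms of the Lie algebra alone, and this is what allows one to find fixed
points for a subalgebra of $\fg$.

The argument depends on the invariant bilinear form of $\fg$ and on the
Casimir operator, which are available only when $A$ is symmetrizable. Other
parts of the theory have been freed from this assumption. Kumar and Mathieu
obtained character formulas for arbitrary matrices \cite{Kumar,Mathieu},
and the theory of buildings gives access to the isomorphism problem for
Kac--Moody groups \cite{Caprace}. The latter does not answer the question
for Lie algebras, because it is not clear beforehand that an isomorphism of
Lie algebras respects the groups. A cohomological proof of the conjugacy
theorem exists for affine algebras \cite{ChernousovEtAl}, and the theorem
was recently extended to affine superalgebras \cite{BarSever}. As far as we
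know, the case of a non-symmetrizable Kac--Moody algebra has remained open.

We prove the following statements for every generalized Cartan matrix.
(1)~The Pl\"ucker relations cut out the cone $G\cdot kv_\lambda$ in
$L(\lambda)$, as a set. (2)~All the split Cartan subalgebras of $\fg$ are
conjugate under $G$. The same holds for the derived algebra $\fg'$ and for
the quotient $\gbar$ of $\fg'$ by its center. (3)~Each of the Lie algebras
$\fg$, $\fg'$ and $\gbar$ determines $A$ up to a reordering of the indices.
The proof of (3) also describes all the automorphisms of $\gbar$.

The method has a parallel in Baumann's work on Mirkovi\'c--Vilonen
polytopes~\cite{Baumann}. To a homogeneous element of a graded bialgebra,
Baumann attaches the convex hull of the degrees that occur in its coproduct.
He shows that the elements of the classical bases factorize at each vertex
of this polytope, and he deduces that its edges are parallel to roots.
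Now the coproduct of an enveloping algebra is induced by the diagonal
embedding $\fg\to\fg\times\fg$, so it is attached to the trivial double
covering of the Dynkin diagram. Other coverings yield polytopes in the same
way. We use an infinite covering $\widehat A$ which is always symmetrizable.
It gives an embedding of $L(\lambda)$ in a module for $\widehat A$, which we
call the twisted coproduct, hence a polytope for each nonzero vector $v$.

The Casimir operator of $\widehat A$ does not descend to $\fg$, because the
deck transformations rescale it. The constraints that it puts on polytopes
are however insensitive to scaling. If $v$ satisfies the Pl\"ucker
relations, then the edges of its polytope are parallel to roots of
$\widehat A$ and there is a lowest vertex. Comparing the polytope with its
images under the deck transformations, we find that near this vertex, the
twisted coproduct of $v$ behaves in the same way on all the sheets. A single
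element of $G$ can therefore raise the vertex, and (1) follows by induction.

This use of vertices is partly inspired by
\cite{Baumann}; none of its theorems is invoked. Convex hulls of weights
already occur in \cite{PetersonKac}. Proposition~\ref{pr:Edges} below is
essentially due to Peterson and Kac, and we follow their route from (1) to
(2) and (3), with Lemma~\ref{le:Open} as a substitute for the invariant form.
Coverings of Dynkin diagrams are classical as well. The embedding of
$\widehat{\mathfrak{sl}}_n$ in $\mathfrak{gl}_\infty$ that underlies the
reductions of the KP hierarchy \cite{DateEtAl} is the prototype of ours, and
more general coverings are used in \cite{HainkeKohlLevy,Shi,Webster}.

Section~\ref{se:Polytopes} studies polytopes in the symmetrizable case and
ends with the comparison of two lowest vertices
(Proposition~\ref{pr:Compare}). In section~\ref{se:Plucker} we construct
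the twisted coproduct and prove (1) (Theorem~\ref{th:Plucker}).
Section~\ref{se:Conjugacy} contains a conjugacy theorem for solvable
subalgebras (Theorem~\ref{th:Solvable}), from which we deduce (2) and (3)
(Theorems~\ref{th:Cartan} and~\ref{th:Isom}).

\section{Polytopes of aligned vectors}
\label{se:Polytopes}

\subsection{Notation}
\label{ss:Notation}
Our reference for Kac--Moody algebras is \cite{Kac}. The results that we
quote from this book concern objects defined over $\mathbb Q$ and hold over
any field $k$ of characteristic zero.

Let $A=(a_{i,j})$ be a generalized Cartan matrix indexed by a finite set $I$.
We fix a realization $(\fh,\{\alpha_i\},\{h_i\})$ defined over $\mathbb Q$,
with $\alpha_j(h_i)=a_{i,j}$. Let $\widetilde\fg$ be the Lie algebra generated
by $\fh$ and by elements $e_i$ and $f_i$, subject to the relations
\begin{equation}
\label{eq:Chevalley}
[h,h']=0,\quad[h,e_i]=\alpha_i(h)e_i,\quad[h,f_i]=-\alpha_i(h)f_i,\quad
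[e_i,f_j]=\delta_{i,j}h_i
\end{equation}
for $h$ and $h'$ in $\fh$. The Kac--Moody algebra $\fg$ is the quotient of
$\widetilde\fg$ by the largest ideal that meets $\fh$ trivially. We write
$\fg=\fn_-\oplus\fh\oplus\fn_+$ and $\fb_\pm=\fh\oplus\fn_\pm$. The
definition has the following consequence (\cite{Kac}, Lemma~1.5).
\begin{itemize}
\item[($*$)]
A nonzero root vector in $\fn_-$ does not commute with all the $e_i$, so
successive brackets with these elements turn it into a nonzero multiple of
some $f_j$. The same holds for $\fn_+$, with $e$ and $f$ exchanged.
\end{itemize}

We denote the root lattice by $Q$, the monoid generated by the simple roots
by $Q_+$, the height function by $\height$, the set of roots by
$\Phi=\Phi_+\sqcup\Phi_-$ and the Weyl group by $W$. The derived algebra
$\fg'$ meets $\fh$ along the span $\fh'$ of the $h_i$. The algebras $\fg$ and
$\fg'$ have the same center $\fc$, which is the common kernel of the
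$\alpha_i$ in $\fh$ (\cite{Kac}, Proposition~1.6). We set $\gbar=\fg'/\fc$
and $\hbarr=\fh'/\fc$.

The Kac--Moody group $G$ is generated by the operators $\exp(ce_i)$ and
$\exp(cf_i)$, for $(i,c)\in I\times k$, acting simultaneously on all the
integrable $\fg$-modules, among which $\fg$ itself. The element
$\overline s_i=\exp(-e_i)\exp(f_i)\exp(-e_i)$ permutes the weight spaces
according to the simple reflection $s_i$.

A weight $\lambda$ is called dominant if $\lambda(h_i)\in\mathbb N$ for all
$i$. Twisting by a character of $\fg$ changes nothing in what follows, so we
take all weights rational. We denote by $L(\lambda)$ the irreducible module
with highest weight $\lambda$ and we choose a highest weight vector
$v_\lambda$ in it.

\subsection{Cutting along a face}
\label{ss:Cutting}
Let $x=\sum x_\mu$ be a nonzero element of a vector space graded by a coset
of $Q$. We set $\supp x=\{\mu\mid x_\mu\neq0\}$ and we denote the convex
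hull of this set by $\Pol(x)$. A linear form $\theta$ on
$Q\otimes_{\mathbb Z}\mathbb R$ selects the face of $\Pol(x)$ on which it is
maximal. We denote by $x^\theta$ the sum of the components $x_\mu$ with $\mu$
in this face.

\begin{definition}
Let $\lambda$ and $\lambda'$ be dominant weights and let
$C(\lambda,\lambda')$ be the submodule of $L(\lambda)\otimes L(\lambda')$
generated by $v_\lambda\otimes v_{\lambda'}$. Two vectors $x\in L(\lambda)$
and $y\in L(\lambda')$ are \textit{aligned} if they are nonzero and if
$x\otimes y\in C(\lambda,\lambda')$. We denote by $\X(\lambda)$ the set of
vectors in $L(\lambda)$ that are aligned with themselves.
\end{definition}

The set $\X(\lambda)$ is stable under $G$ and contains $k^\times v_\lambda$.
The tensor $x^\theta\otimes y^\theta$ is equal to $(x\otimes y)^\theta$, so
is a sum of weight components of $x\otimes y$. Therefore $x^\theta$ and
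$y^\theta$ are aligned whenever $x$ and $y$ are.

\emph{In the rest of section~\ref{se:Polytopes}, we assume that $A$ is
symmetrizable.} We fix a nondegenerate invariant symmetric bilinear form on
$\fg$, defined over $\mathbb Q$, such that the numbers
$d_i=(\alpha_i,\alpha_i)/2$ are positive.

\begin{lemma}
\label{le:Ineq}
Let $\mu$ and $\nu$ be weights of $L(\lambda)$ and $L(\lambda')$,
respectively. Then $(\mu,\nu)\leq(\lambda,\lambda')$. If $\lambda=\lambda'$
and equality holds, then $\mu=\nu$ and this weight is in $W\lambda$.
\end{lemma}

\begin{proof}
Acting by $W$, we may assume that $\mu$ is dominant. Then
$$(\lambda,\lambda')-(\mu,\nu)=(\lambda-\mu,\lambda')+(\mu,\lambda'-\nu)$$
is the sum of two nonnegative terms. For each weight $\eta\neq\lambda$ of
$L(\lambda)$, the difference $\lambda-\eta$ involves a simple root $\alpha_i$
such that $f_iv_\lambda\neq0$, so $(\lambda-\eta,\lambda)>0$. In the equality
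case we thus get first $\mu=\lambda$ and then $\nu=\lambda$.
\end{proof}

For $\gamma\in\Phi\cup\{0\}$, let
$\Omega_\gamma\in\fg_\gamma\otimes\fg_{-\gamma}$ be the tensor dual to the
invariant form. Thus $\Omega_0$ acts on
$L(\lambda)_\mu\otimes L(\lambda')_\nu$ by the scalar $(\mu,\nu)$, and
$\Omega_{\alpha_i}=d_i\,e_i\otimes f_i$. The Casimir operator acts on a
module of highest weight $\eta$ by the scalar $(\eta+2\rho,\eta)$, where
$\rho(h_i)=1$ for all $i$ (\cite{Kac}, Corollary~2.6). Comparing its actions
on $L(\lambda)$, $L(\lambda')$ and $C(\lambda,\lambda')$, we obtain
\begin{equation}
\label{eq:Casimir}
\sum_{\gamma\in\Phi\cup\{0\}}\Omega_\gamma\,z=(\lambda,\lambda')\,z
\qquad\text{for all }z\in C(\lambda,\lambda').
\end{equation}

\begin{proposition}
\label{pr:Edges}
Let $x\in\X(\lambda)$.
\begin{enumerate}
\item
The vertices of $\Pol(x)$ belong to $W\lambda$.
\item
Let $\mu$ be an endpoint of an edge of $\Pol(x)$, and let $\mu+\gamma$ be the
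point of $\supp x$ that comes next after $\mu$ on this edge. Then $\gamma$
is a root.
\item
There is a unique vertex $\mu$ such that $\supp x\subset\mu+Q_+$.
\end{enumerate}
\end{proposition}

\begin{proof}
Cutting $x$ at a vertex $\mu$, we see that $z=x_\mu\otimes x_\mu$ lies in
$C(\lambda,\lambda)$. The component of \eqref{eq:Casimir} in
$L(\lambda)_\mu\otimes L(\lambda)_\mu$ gives $(\mu,\mu)=(\lambda,\lambda)$,
and (i) follows from Lemma~\ref{le:Ineq}.

In the situation of (ii), we cut $x$ along the edge and extract the component
of weight $2\mu+\gamma$ from the tensor square. This shows that
$$z=x_\mu\otimes x_{\mu+\gamma}+x_{\mu+\gamma}\otimes x_\mu$$
lies in $C(\lambda,\lambda)$. If $\gamma$ were not a root, then only
$\Omega_0$ would contribute to the component of \eqref{eq:Casimir} in
$L(\lambda)_\mu\otimes L(\lambda)_{\mu+\gamma}$. We would get
$(\mu,\mu+\gamma)=(\lambda,\lambda)$, contrary to Lemma~\ref{le:Ineq}.

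Lastly, choose a vertex $\mu$ for which $\height(\lambda-\mu)$ is maximal.
The roots that direct the edges issuing from $\mu$ have nonnegative height,
so they are positive. A polytope is contained in the cone spanned by the
edges at any one of its vertices, whence $\supp x\subset\mu+Q_+$. Uniqueness
is clear.
\end{proof}

\subsection{The lowest vertex}
\label{ss:Lowest}
We call the weight $\mu$ in Proposition~\ref{pr:Edges}~(iii) the
\textit{lowest vertex} of $x$. For two aligned vectors, the components near
the lowest vertices are related as follows.

\begin{proposition}
\label{pr:Compare}
Let $x\in\X(\lambda)$, let $\mu$ be its lowest vertex, and let $i\in I$ be
such that $\mu(h_i)<0$.
\begin{enumerate}
\item
There is a unique scalar $c_i(x)$ such that
$x_{\mu+\alpha_i}=c_i(x)\,e_ix_\mu$.
\item
Let $y\in\X(\lambda')$ be aligned with $x$ and let $\nu$ be its lowest
vertex. Then $\nu(h_i)\leq0$, and if $\nu(h_i)<0$, then $c_i(y)=c_i(x)$.
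\end{enumerate}
\end{proposition}

\begin{proof}
Since $\mu(h_i)<0$, the vector $e_ix_\mu$ is not zero. Let $y$ be as in (ii).
The component of weight $\mu+\nu$ of $x\otimes y$ is $x_\mu\otimes y_\nu$,
and applying \eqref{eq:Casimir} to it, we find
$(\mu,\nu)=(\lambda,\lambda')$. As $\mu+\alpha_i$ is a weight of
$L(\lambda)$, Lemma~\ref{le:Ineq} yields $(\alpha_i,\nu)\leq0$, that is,
$\nu(h_i)\leq0$.

The component of weight $\mu+\nu+\alpha_i$ of $x\otimes y$ is
$x_{\mu+\alpha_i}\otimes y_\nu+x_\mu\otimes y_{\nu+\alpha_i}$. We apply
\eqref{eq:Casimir} to it, project onto
$L(\lambda)_{\mu+\alpha_i}\otimes L(\lambda')_\nu$ and divide by $d_i$.
The outcome is
\begin{equation}
\label{eq:Step}
\nu(h_i)\;x_{\mu+\alpha_i}\otimes y_\nu+e_ix_\mu\otimes f_iy_{\nu+\alpha_i}=0.
\end{equation}

Taking $y=x$ in \eqref{eq:Step}, we obtain (i), together with the relation
$f_ix_{\mu+\alpha_i}=-c_i(x)\,\mu(h_i)\,x_\mu$. If $\nu(h_i)<0$, then the
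same relation holds for $y$ and $\nu$, and \eqref{eq:Step} becomes
$\nu(h_i)\,(c_i(x)-c_i(y))\,e_ix_\mu\otimes y_\nu=0$. Therefore
$c_i(x)=c_i(y)$.
\end{proof}

\section{The Pl\"ucker relations}
\label{se:Plucker}
From now on $A$ is an arbitrary generalized Cartan matrix.

\subsection{A symmetrizable covering}
\label{ss:Covering}
Let $\Gamma$ be the multiplicative group of positive rational numbers and
let $\widehat I=I\times\Gamma$. We write $\widehat I_i$ for the fiber
$\{i\}\times\Gamma$. We define a matrix $\widehat A$ indexed by
$\widehat I$ by
$$\widehat a_{(i,s),(j,t)}=
\begin{cases}a_{i,j}&\text{if }s\,a_{i,j}=t\,a_{j,i},\\
0&\text{otherwise.}\end{cases}$$
This is a generalized Cartan matrix, of infinite size. In its Dynkin diagram,
each node has finitely many neighbors and two nodes in the same fiber are
never adjacent. The definition gives
\begin{equation}
\label{eq:Covering}
s\,\widehat a_{(i,s),(j,t)}=t\,\widehat a_{(j,t),(i,s)}\qquad\text{and}\qquad
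\sum_{s\in\Gamma}\widehat a_{(i,s),(j,t)}=a_{i,j}.
\end{equation}
By the first equation, the principal submatrix $\widehat A_S$ is
symmetrizable for each finite subset $S\subset\widehat I$. For $t\in\Gamma$,
the permutation $\sigma_t:(i,s)\mapsto(i,ts)$ preserves $\widehat A$.

\begin{example}
Take $I=\{1,2,3\}$ and $a_{1,2}=-2$, all the other off-diagonal entries being
$-1$. This matrix is not symmetrizable. The connected components of the
diagram of $\widehat A$ are the doubly infinite chains
$$\ldots,\ (1,s),\ (2,2s),\ (3,2s),\ (1,2s),\ (2,4s),\ \ldots$$
in which every third bond is double.
\end{example}

Let $\widehat Q$ be the free abelian group with basis
$\{\alpha_p\}_{p\in\widehat I}$ and let $\widehat Q_+$ be the submonoid
generated by this basis. By a root of $\widehat A$, we mean a root of one of
the matrices $\widehat A_S$.

Let $\Lambda=(\Lambda_p)_{p\in\widehat I}$ be a finitely supported family of
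nonnegative integers. For each finite set $S$ that contains its support, let
$L_S(\Lambda)$ be the irreducible highest weight module over the Kac--Moody
algebra of $\widehat A_S$ whose highest weight takes the value $\Lambda_p$
on $h_p$. If $S\subset S'$, then $L_S(\Lambda)$ identifies with the subspace
of $L_{S'}(\Lambda)$ generated from the highest weight vector by the $f_p$
with $p\in S$, because integrable highest weight modules are irreducible in
the symmetrizable case (\cite{Kac}, Corollary~10.4). We denote the union of
these spaces by $\widehat L(\Lambda)$ and its highest weight vector by
$v_\Lambda$.

The space $\widehat L(\Lambda)$ carries operators $e_p$, $f_p$ and $h_p$ for
all $p\in\widehat I$. It is graded by formal weights
$\mu=\Lambda-\sum n_q\alpha_q$ in $\Lambda-\widehat Q_+$, and $h_p$ acts in
weight $\mu$ by the scalar $\mu(h_p)=\Lambda_p-\sum n_q\,\widehat a_{p,q}$.
It also carries a symmetric bilinear form for which $e_p$ and $f_p$ are
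adjoint and distinct weight spaces are orthogonal. The vectors
$f_{p_1}\cdots f_{p_n}v_\Lambda$ span a $\mathbb Q$-structure of
$\widehat L(\Lambda)$, on which this form is positive definite
(\cite{Kac}, Theorem~11.7, applied to the matrices $\widehat A_S$).

\subsection{The twisted coproduct}
\label{ss:Twisted}
Let $x\in\widehat L(\Lambda)$ be a weight vector. For all but finitely many
$p$, we have $e_px=h_px=0$, hence $f_px=0$ by integrability. We can thus
define operators
$$E_i=\sum_{p\in\widehat I_i}e_p\qquad\text{and}\qquad
F_i=\sum_{p\in\widehat I_i}f_p$$
on $\widehat L(\Lambda)$. We say that $\Lambda$ \textit{lifts} a dominant
weight $\lambda$ of $\fg$ if $\sum_{p\in\widehat I_i}\Lambda_p=\lambda(h_i)$
for each $i\in I$. Every dominant weight has a lift.

\begin{proposition}
\label{pr:Twisted}
Assume that $\Lambda$ lifts $\lambda$. Then there is an injective linear map
$\Delta_\Lambda:L(\lambda)\to\widehat L(\Lambda)$ that sends $v_\lambda$ to
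$v_\Lambda$ and that intertwines $e_i$ with $E_i$ and $f_i$ with $F_i$.
\end{proposition}

\begin{proof}
Let $\pi:\widehat Q\to Q$ be the linear map that sends $\alpha_{(i,s)}$ to
$\alpha_i$. We let $\fh$ act on the component of weight $\Lambda-\beta$ of
$\widehat L(\Lambda)$ through $\lambda-\pi(\beta)$. By the second equation in
\eqref{eq:Covering}, the element $h_i$ then acts as
$\sum_{p\in\widehat I_i}h_p$. It follows that $\fh$ and the operators $E_i$
and $F_i$ satisfy the relations \eqref{eq:Chevalley}, so
$\widehat L(\Lambda)$ is a $\widetilde\fg$-module.

The submodule $M$ generated by $v_\Lambda$ is a highest weight module with
highest weight $\lambda$. It is spanned by the vectors
$F_{i_1}\cdots F_{i_n}v_\Lambda$, which belong to the $\mathbb Q$-structure,
so the bilinear form is nondegenerate on $M$. A proper submodule of $M$ has
no component of weight $\lambda$, hence is orthogonal to $v_\Lambda$. Since
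$E_i$ and $F_i$ are adjoint, it is orthogonal to the whole of $M$, so is
zero. Thus $M$ is the irreducible $\widetilde\fg$-module with highest weight
$\lambda$, and this module is $L(\lambda)$.
\end{proof}

\begin{remark}
Suppose that $A$ is symmetric. Then $\widehat A$ is the direct sum of copies
of $A$ indexed by $\Gamma$. If $\Lambda$ is carried by two of these copies,
where it restricts to $\lambda'$ and $\lambda''$, then
$\widehat L(\Lambda)=L(\lambda')\otimes L(\lambda'')$ and
$$\Delta_\Lambda(uv_\lambda)=\Delta(u)\,(v_{\lambda'}\otimes v_{\lambda''})$$
for all $u\in U(\fn_-)$, where $\Delta$ is the coproduct. For $u$ homogeneous
and for $\lambda'$ and $\lambda''$ large, the polytope of this vector is a
translate of the convex hull of the bidegrees that occur in $\Delta(u)$. This
is the construction of \cite{Baumann}, applied to $U(\fn_-)$, and it is our
reason for calling $\Delta_\Lambda$ a twisted coproduct.
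\end{remark}

The permutation $\sigma_t$ induces a linear bijection
$\widehat L(\Lambda)\to\widehat L(\sigma_t\Lambda)$, again denoted by
$\sigma_t$, which sends $v_\Lambda$ to $v_{\sigma_t\Lambda}$ and intertwines
$e_p$ and $f_p$ with $e_{\sigma_t(p)}$ and $f_{\sigma_t(p)}$. It commutes
with the operators $E_i$ and $F_i$.

We say that vectors $x\in\widehat L(\Lambda)$ and $y\in\widehat L(\Lambda')$
are aligned if they are so in $L_S(\Lambda)$ and $L_S(\Lambda')$ for all
large enough finite sets $S$. Polytopes, lowest vertices and the scalars
$c_p$ do not change when $S$ grows. Propositions~\ref{pr:Edges}
and~\ref{pr:Compare} therefore hold for the matrix $\widehat A$.

\begin{lemma}
\label{le:Shifts}
Let $v\in\X(\lambda)$ and let $x=\Delta_\Lambda(v)$. Then $\sigma_sx$ and
$\sigma_tx$ are aligned for all $s$ and $t$ in $\Gamma$.
\end{lemma}

\begin{proof}
The tensor $v\otimes v$ is obtained from $v_\lambda\otimes v_\lambda$ by
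applying a noncommutative polynomial in the $f_i$. Hence
$\sigma_sx\otimes\sigma_tx$ is obtained from
$v_{\sigma_s\Lambda}\otimes v_{\sigma_t\Lambda}$ by applying the same
polynomial in the $F_i$. Only finitely many operators $f_p$ contribute to
the result.
\end{proof}

\subsection{Raising the lowest vertex}
\label{ss:Raising}
We fix a dominant weight $\lambda$ and a lift $\Lambda$. For
$v\in\X(\lambda)$, the vector $\Delta_\Lambda(v)$ is aligned with itself, so
has a lowest vertex. We denote this vertex by $\mu(v)$.

\begin{lemma}
\label{le:Coherent}
Let $v\in\X(\lambda)$, set $x=\Delta_\Lambda(v)$ and $\mu=\mu(v)$, and assume
that $\mu\neq\Lambda$. Then there exist $i\in I$ and $c\in k$ such that
$$\mu(h_q)\leq0\quad\text{and}\quad x_{\mu+\alpha_q}=c\,e_qx_\mu
\qquad\text{for all }q\in\widehat I_i,$$
and at least one of these inequalities is strict.
\end{lemma}

\begin{proof}
By Proposition~\ref{pr:Edges}~(i), the weight $\mu$ is conjugate to $\Lambda$
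under the Weyl group of some $\widehat A_S$. Since $\mu\neq\Lambda$, it is
not dominant, so $\mu(h_p)<0$ for some $p=(i,s)$. We set $c=c_p(x)$.

Let $q\in\widehat I_i$ and choose $t$ so that $\sigma_t(q)=p$. The lowest
vertex $\nu$ of $y=\sigma_tx$ satisfies $\nu(h_p)=\mu(h_q)$. By
Lemma~\ref{le:Shifts}, we can apply Proposition~\ref{pr:Compare} to $x$ and
$y$ at the node $p$. We get $\mu(h_q)\leq0$. If this inequality is strict,
then moreover $c_q(x)=c_p(y)=c$. If it is an equality, then
$(\mu,\mu+\alpha_q)=(\mu,\mu)=(\Lambda,\Lambda)$, so $\mu+\alpha_q$ is not a
weight of $\widehat L(\Lambda)$ by Lemma~\ref{le:Ineq}, and both
$x_{\mu+\alpha_q}$ and $e_qx_\mu$ are zero.
\end{proof}

\begin{theorem}
\label{th:Plucker}
For every generalized Cartan matrix and every dominant weight $\lambda$, we
have $\X(\lambda)=G\cdot k^\times v_\lambda$. The weight vectors that belong
to $\X(\lambda)$ have their weights in $W\lambda$.
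\end{theorem}

\begin{proof}
Let $v\in\X(\lambda)$ and set $x=\Delta_\Lambda(v)$ and $\mu=\mu(v)$. We show
that $v\in G\cdot k^\times v_\lambda$ by induction on $\height(\Lambda-\mu)$.
If $\mu=\Lambda$, then $\supp x=\{\Lambda\}$ and $v$ is a multiple of
$v_\lambda$. Otherwise we take $i$ and $c$ as in Lemma~\ref{le:Coherent} and
we consider
$$v'=\exp(-ce_i)\,v\qquad\text{and}\qquad v''=\overline s_i\,v'.$$
Both vectors are in $\X(\lambda)$. We denote their images under
$\Delta_\Lambda$ by $x'$ and $x''$.

The vector $x'=\exp(-cE_i)\,x$ has the same lowest vertex $\mu$ as $x$, and
for each $q\in\widehat I_i$ we have
$$x'_{\mu+\alpha_q}=x_{\mu+\alpha_q}-c\,e_qx_\mu=0.$$
By Proposition~\ref{pr:Edges}~(ii), the edges of $\Pol(x')$ issuing from
$\mu$ are therefore directed by positive roots $\gamma_1$, \dots, $\gamma_n$
of $\widehat A$, none of which is of the form $\alpha_q$ with
$q\in\widehat I_i$. We have
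$\Pol(x')\subset\mu+\sum_l\mathbb R_{\geq0}\,\gamma_l$.

The copies of $\mathfrak{sl}_2$ indexed by $\widehat I_i$ commute with each
other, and all but finitely many of them annihilate a given vector. Hence
the operator $\exp(-E_i)\exp(F_i)\exp(-E_i)$, which sends $x'$ to $x''$, is
the product of the $\overline s_q$ for $q\in\widehat I_i$. It permutes the
weight spaces according to the product $r$ of the simple reflections $s_q$,
namely
$$r(\eta)=\eta-\sum_{q\in\widehat I_i}\eta(h_q)\,\alpha_q.$$
Each of these reflections permutes the set of positive roots that are not
in $\{\alpha_q\mid q\in\widehat I_i\}$, so the roots $r(\gamma_l)$ are
positive. Since $\Pol(x'')=r(\Pol(x'))$, we conclude that $\mu(v'')=r(\mu)$.
By Lemma~\ref{le:Coherent}, the difference $r(\mu)-\mu$ is a nonzero element
of $\widehat Q_+$. The induction hypothesis applies to $v''$, and the first
assertion follows.

If $v$ is a weight vector, then $\height(\Lambda-\eta)$ is the same for all
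$\eta\in\supp x$, which forces $c=0$. Then $v''=\overline s_iv$ is again a
weight vector, and the same induction proves the second assertion.
\end{proof}

\section{Conjugacy theorems}
\label{se:Conjugacy}

\subsection{Locally finite subalgebras}
\label{ss:LocFin}
Given a module over a Lie algebra $\fa$, we say that a vector is
$\fa$-finite if it lies in a finite-dimensional submodule. We say that a
subalgebra $\fa$ of $\fg$ is \textit{ad-finite} if it is finite-dimensional
and if all the elements of $\fg$ are $\fa$-finite. Our aim here is to
transfer this property from $\fg$ to the modules $L(\lambda)$.

We write $\fg=\bigoplus_{n\in\mathbb Z}\fg^n$ for the grading by the height.
Its components are finite-dimensional. We denote the graded dual of a graded
vector space $M$ by $M^\vee$.

\begin{lemma}
\label{le:Open}
Let $\fa$ be an ad-finite subalgebra. Then there exist a positive integer $m$
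and an $\fa$-stable subspace $\fm$ such that
$\fg^{\geq m}\subset\fm\subset\fn_+$.
\end{lemma}

\begin{proof}
We decompose $\fg$ as the direct sum of two ideals $\fg_{\mathrm f}$ and
$\fg_\infty$, by gathering in $\fg_{\mathrm f}$ the indecomposable blocks of
$A$ whose Kac--Moody algebra is finite-dimensional. The set
$$\mathfrak j=\{y\in\fg\mid[y,\fg^n]=0\text{ for all }n\ll0\}$$
is an ideal, so is graded by $Q$. We claim that
$\mathfrak j\subset\fg_{\mathrm f}+\fc$. If not, then by ($*$) this ideal
contains some $e_j$ or $f_j$ that belongs to $\fg_\infty$, hence it contains
all the $e_i$ with $i$ in the same block as $j$. Using ($*$) again, we see
that this block has no roots of very negative height, which is absurd.

We choose $d$ so that $\fa\subset\bigoplus_{|n|\leq d}\fg^n$, and a
finite-dimensional $\fa$-stable subspace $Z_0$ that contains this sum. The
subspace $P=Z_0+\fn_+$ is $\fa$-stable, because
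$[\fa,\fg^{>d}]\subset\fn_+$. It is contained in $\fg^{\geq-d'}$ for some
integer $d'$. We will show that for each $\eta\in\fg^\vee$, the restriction
$\eta|_P$ is an $\fa$-finite element of the dual $P^*$.

Let $Z$ be a finite-dimensional $\fa$-stable subspace of $\fg$. Then
$$P_Z=\{y\in P\mid[y,Z]\subset P\}$$
is $\fa$-stable, and it has finite codimension in $P$ since it contains
$\fg^{\geq n}$ for large $n$. The linear forms on $P$ that vanish on $P_Z$
are thus $\fa$-finite.

Let $F\subset\fg^\vee$ be the span of the forms $y\mapsto\xi([y,z])$, where
$z\in\fg$ is homogeneous and where $\xi\in(\fg^n)^*$ for some $n<-d'$. Such a
form vanishes on $P_Z$ as soon as $Z$ contains $z$, so the elements of $F$
have $\fa$-finite restrictions to $P$. The subspace $F$ is graded and its
annihilator in $\fg$ is contained in $\mathfrak j$. By the claim above, $F$
therefore contains all the elements of $\fg^\vee$ that vanish on
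$\fg_{\mathrm f}+\fc$.

If $\eta\in\fg^\vee$ vanishes on $\fg_{\mathrm f}$, then the
finite-dimensional space $\fa\cdot\eta$ vanishes on $\fg_{\mathrm f}+\fc$, so
is contained in $F$, and $\eta|_P$ is $\fa$-finite. If $\eta$ vanishes on
$\fg_\infty$, then it lies in the finite-dimensional submodule
$(\fg/\fg_\infty)^*$. Any $\eta$ is the sum of two forms of these kinds, so
$\eta|_P$ is $\fa$-finite in all cases.

Now let $Y$ be the $\fa$-submodule of $P^*$ generated by the restrictions of
the elements of $(\fg^n)^*$ for $-d'\leq n\leq0$. It is finite-dimensional
and consists of restrictions of elements of $\fg^\vee$. Its annihilator
$\fm$ in $P$ is $\fa$-stable, is contained in $\fn_+$, and contains
$\fg^{\geq m}$ for large $m$.
\end{proof}

\begin{lemma}
\label{le:Invariants}
Let $\lambda$ be a dominant weight and let $m$ be a positive integer. Then
the vectors in $L(\lambda)$ annihilated by $\fg^{\geq m}$ form a
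finite-dimensional space.
\end{lemma}

\begin{proof}
This space is graded, and its graded dual is
$M=L(\lambda)^\vee/\fg^{\geq m}L(\lambda)^\vee$. Since $L(\lambda)$ is
irreducible and integrable, $M$ is a cyclic module over the
finite-dimensional Lie algebra $\mathfrak q=\fn_+/\fg^{\geq m}$, and the
$e_i$ act locally nilpotently on it.

The span of the elements of $\mathfrak q$ that act locally nilpotently on $M$
is stable under the automorphisms $\exp(c\ad e_i)$, hence under the $\ad e_i$.
It contains the $e_i$, so is equal to $\mathfrak q$. We can thus find a basis
$(y_1,\ldots,y_n)$ of $\mathfrak q$ made of such elements. If $\xi$ generates
$M$, then $M=k[y_1]\cdots k[y_n]\,\xi$ by the Poincar\'e--Birkhoff--Witt
theorem, and this space is finite-dimensional.
\end{proof}

\begin{proposition}
\label{pr:LocFin}
Let $\fa$ be an ad-finite subalgebra and let $\lambda$ be a dominant weight.
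Then all the vectors in $L(\lambda)$ are $\fa$-finite. If an element
$a\in\fa$ has all its eigenvalues on $\fg$ in $k$, then it has all its
eigenvalues on $L(\lambda)$ in $k$.
\end{proposition}

\begin{proof}
We take $\fm$ as in Lemma~\ref{le:Open}. The space $K$ of vectors in
$L(\lambda)$ annihilated by $\fm$ is $\fa$-stable, contains $v_\lambda$, and
is finite-dimensional by Lemma~\ref{le:Invariants}. As $\fa$ is ad-finite,
the $\fa$-finite vectors form a $\fg$-submodule of $L(\lambda)$. This
submodule is not zero, whence the first assertion.

Let $\chi$ be an eigenvalue of $a$ on $L(\lambda)\otimes_k\overline k$, where
$\overline k$ is an algebraic closure of $k$. The sum of the generalized
eigenspaces for the eigenvalues in $\chi+k$ is a nonzero submodule. By
irreducibility, all the eigenvalues lie in $\chi+k$. Taking the trace of $a$
on $K$, we get $(\dim K)\,\chi\in k$, so $\chi\in k$.
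\end{proof}

\subsection{Solvable subalgebras and Cartan subalgebras}
\label{ss:Cartan}
We can cut a vector with respect to the eigenvalues of an element of $\fg$
as we did with respect to the weights. This provides the fixed points that
we need.

\begin{lemma}
\label{le:Fixed}
Let $v\in\X(\lambda)$ and let $a\in\fg$. Assume that the space $k[a]\,v$ is
finite-dimensional and that the eigenvalues of $a$ on it belong to $k$. Then
this space contains an eigenvector of $a$ that lies in $\X(\lambda)$.
\end{lemma}

\begin{proof}
We decompose $v$ along the generalized eigenspaces of $a$. Let $\chi$ be the
eigenvalue that maximizes a $\mathbb Q$-linear form $k\to\mathbb Q$, chosen
to be injective on the set of eigenvalues, and let $u\in k[a]\,v$ be the
corresponding component of $v$. Then $u\otimes u$ is the component of
$v\otimes v$ for the eigenvalue $2\chi$, so it lies in $C(\lambda,\lambda)$.
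Let $n$ be the largest integer such that $u'=(a-\chi)^nu$ is not zero. Then
$u'$ is an eigenvector, and the equation
$$(a-2\chi)^{2n}(u\otimes u)=\binom{2n}n\,u'\otimes u'$$
shows that $u'\in\X(\lambda)$.
\end{proof}

We fix a weight $\rho$ such that $\rho(h_i)=1$ for all $i$. The stabilizer in
$\fg$ of the line $kv_\rho$ is a subalgebra that contains $\fb_+$ and none of
the $f_i$. By ($*$), it is equal to $\fb_+$.

We also recall the Birkhoff decomposition, which holds for all generalized
Cartan matrices (\cite{KacPeterson}; \cite{Marquis}, chapter~7). Let $U_\pm$
be the subgroup of $G$ generated by the exponentials of the real root
vectors in $\fn_\pm$. Then each element of $G$ can be written as $u_+nu_-$,
where $u_\pm\in U_\pm$ and where $n$ normalizes $\fh$ and permutes the root
spaces according to an element of $W$. For $w\in W$, the set
$\Phi_+\cap w\Phi_-$ is finite and consists of real roots. We denote the sum
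of the corresponding root spaces by $\fn(w)$.

\begin{theorem}
\label{th:Solvable}
Let $\fa$ be a solvable ad-finite subalgebra of $\fg$ whose elements have all
their eigenvalues on $\fg$ in $k$. Then there exist $g\in G$ and $w\in W$
such that $g\cdot\fa\subset\fh\oplus\fn(w)$.
\end{theorem}

\begin{proof}
We choose subalgebras $0=\fa_0\subset\fa_1\subset\cdots\subset\fa_r=\fa$,
each an ideal of codimension one in the next, and we show by induction on $l$
that $\X(\rho)$ contains a common eigenvector for $\fa_l$. For $l=0$ we take
$v_\rho$. Suppose that $\fa_{l-1}$ acts on $v\in\X(\rho)$ through a
character, and pick $a\in\fa_l\setminus\fa_{l-1}$. By
Proposition~\ref{pr:LocFin}, the vector $v$ lies in a finite-dimensional
$\fa$-module on which the eigenvalues of $a$ belong to $k$. By the invariance
lemma from the proof of Lie's theorem, $\fa_{l-1}$ acts on the whole of
$k[a]\,v$ through the same character. Lemma~\ref{le:Fixed} then provides a
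common eigenvector for $\fa_l$ in $\X(\rho)$.

By Theorem~\ref{th:Plucker}, the subalgebra $\fa$ thus stabilizes a line
$g_+\cdot kv_\rho$ with $g_+\in G$, so $\fa\subset g_+\cdot\fb_+$. The
Chevalley involution exchanges $\fb_+$ and $\fb_-$ and normalizes the image
of $G$ in the automorphism group of $\fg$. Applying what precedes to the
image of $\fa$ under this involution, we find $g_-\in G$ such that
$\fa\subset g_-\cdot\fb_-$. We write $g_+^{-1}g_-=u_+nu_-$ and we set
$g=(g_+u_+)^{-1}$. Then $g\cdot\fa$ is contained in
$\fb_+\cap n\cdot\fb_-$, which is of the form $\fh\oplus\fn(w)$.
\end{proof}

We say that a Lie algebra acts diagonalizably on a module if this module is
a sum of one-dimensional submodules. A \textit{split Cartan subalgebra} of a
Lie algebra $\mathfrak s$ is a subalgebra which is maximal among those that
act diagonalizably on $\mathfrak s$.

\begin{theorem}
\label{th:Cartan}
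Any subalgebra of $\fg$ that acts diagonalizably on $\gbar$ is conjugate
under $G$ to a subalgebra of $\fh$. The split Cartan subalgebras of $\fg$,
$\fg'$ and $\gbar$ are the conjugates under $G$ of $\fh$, $\fh'$ and
$\hbarr$, respectively.
\end{theorem}

\begin{proof}
Let $\fa\subset\fg$ act diagonalizably on $\gbar$. By ($*$), the kernel of
the action of $\fg$ on $\gbar$ is $\fc$, so $[\fa,\fa]\subset\fc$. The Lie
algebra $\gbar$ is generated by finitely many common eigenvectors for $\fa$,
so $\fa$ is finite-dimensional. Since $\fa$ acts trivially on the
finite-dimensional spaces $\fc$ and $\fg/\fg'$, it satisfies the assumptions
of Theorem~\ref{th:Solvable}. We may therefore assume that
$\fa\subset\fh\oplus\fn(w)$.

We list the roots $\beta_1$, \dots, $\beta_n$ of $\fn(w)$ by weakly
increasing height and we set $\fu_l=\bigoplus_{j\geq l}\fg_{\beta_j}$. Thus
$[\fu_l,\fu_l]\subset\fu_{l+1}$ and $\fu_{n+1}=0$. It suffices to show that
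if $\fa\subset\fh\oplus\fu_l$, then a conjugate of $\fa$ is contained in
$\fh\oplus\fu_{l+1}$. Let $\beta=\beta_l$. For $a\in\fa$, we denote the
components of $a$ in $\fh$ and $\fg_\beta$ by $a_0$ and $a_\beta$. The
inclusion $[\fa,\fa]\subset\fc$ gives
$$\beta(a_0)\,b_\beta=\beta(b_0)\,a_\beta\qquad
\text{for all $a$ and $b$ in $\fa$.}$$

Suppose that $\beta(b_0)\neq0$ for some $b\in\fa$, and set
$y=b_\beta/\beta(b_0)$. Since $\beta$ is real, the automorphism
$\exp(\ad y)$ comes from $G$. Modulo $\fu_{l+1}$, it sends each $a\in\fa$ to
$a_0+a_\beta-\beta(a_0)\,y=a_0$, as desired.

Suppose now that $\beta(a_0)=0$ for all $a\in\fa$. Then $\ad a$ has square
zero on the subquotient $(\fh'\oplus\fu_l)/(\fc\oplus\fu_{l+1})$ of $\gbar$.
Being diagonalizable, it vanishes there. As it sends the coroot $\beta^\vee$
to $-2a_\beta$, we get $a_\beta=0$. The first assertion is proved.

A subalgebra that acts diagonalizably on $\fg$ or on $\fg'$ also does so on
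$\gbar$, and a subalgebra of $\gbar$ can be replaced by its preimage in
$\fg'$. In each of our three Lie algebras, a subalgebra that acts
diagonalizably is thus contained in a conjugate of $\fh$, $\fh'$ or $\hbarr$.
These conjugates act diagonalizably and have the same dimension, so they are
exactly the maximal ones.
\end{proof}

\subsection{Isomorphisms}
\label{ss:Isom}
When $A$ is singular, distinct roots may have the same restriction to $\fh'$,
and the grading of $\gbar$ by $Q$ cannot be read off directly from the action
of $\hbarr$. We will recover it by cutting once more at vertices.

\begin{lemma}
\label{le:Real}
Let $y$ be a nonzero root vector such that $\ad y$ is locally nilpotent on
$\gbar$. Then its weight $\beta$ is a real root.
\end{lemma}\begin{proof}
Using the Chevalley involution, we may assume that $\beta$ is negative. The
subalgebra $ky$ is ad-finite, and the vectors $y^nv_\rho$ have distinct
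weights, so by Proposition~\ref{pr:LocFin} there is a largest $n$ such that
$y^nv_\rho\neq0$. We have $n\geq1$ because $y\notin\fb_+$. By
Lemma~\ref{le:Fixed}, the weight vector $y^nv_\rho$ is in $\X(\rho)$, and
Theorem~\ref{th:Plucker} gives $w\in W$ such that $w(\rho+n\beta)=\rho$.
Then $n\,w\beta=\rho-w\rho$ lies in $Q_+$. Since $W$ preserves the set of
negative imaginary roots (\cite{Kac}, Proposition~5.2), $\beta$ is real.
\end{proof}

A root basis of $\Phi$ is a linearly independent set of roots such that each
root is, up to sign, a linear combination of them with nonnegative integer
coefficients. If $A$ is an indecomposable generalized Cartan matrix, then any
root basis is conjugate under $W$ to $\{\alpha_i\}$ or to $\{-\alpha_i\}$
(\cite{Kac}, Proposition~5.9). For a general $A$, each root belongs to a
single indecomposable block, so a root basis is the union of root bases of
the blocks.

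In the next statement, the objects attached to a second generalized Cartan
matrix $\dot A$ are marked with a dot.

\begin{theorem}
\label{th:Isom}
Let $\varphi:\dot\fg'/\dot\fc\to\fg'/\fc$ be an isomorphism of Lie algebras.
After composing $\varphi$ with an element of $G$ and with the Chevalley
involutions of some indecomposable blocks of $A$, we have
$$\varphi(\dot e_i)=c_i\,e_{\tau(i)}\qquad\text{and}\qquad
\varphi(\dot f_i)=c_i^{-1}f_{\tau(i)},$$
where the $c_i$ are nonzero scalars and where $\tau:\dot I\to I$ is a
bijection such that $\dot a_{i,j}=a_{\tau(i),\tau(j)}$.
\end{theorem}

\begin{proof}
By Theorem~\ref{th:Cartan}, we may assume that $\varphi$ maps
$\dot\fh'/\dot\fc$ onto $\hbarr$. We fix $i\in\dot I$ and set
$e=\varphi(\dot e_i)$ and $f=\varphi(\dot f_i)$. These are eigenvectors for
$\hbarr$, with opposite nonzero characters; moreover $[e,f]\in\hbarr$ and
$\ad e$ is locally nilpotent. We claim that $e$ and $f$ are homogeneous for
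the grading of $\gbar$ by $Q$.

Let $\theta$ be a linear form that is injective on $\supp e$ and on
$\supp f$. Then $e^\theta$ and $f^\theta$ are root vectors, say of weights
$\beta$ and $\gamma$. If $z\in\gbar$ is homogeneous of degree $\eta$, then
$(\ad e^\theta)^nz$ is the component of degree $n\beta+\eta$ of
$(\ad e)^nz$. Hence $\ad e^\theta$ is locally nilpotent, and $\beta$ is real
by Lemma~\ref{le:Real}. The roots $\beta$ and $\gamma$ are opposite on
$\fh'$, so $\gamma(\beta^\vee)=-2$. As the copy of $\mathfrak{sl}_2$ attached
to $\beta$ acts integrably on $\gbar$, it follows that
$[e^\theta,f^\theta]\neq0$. This bracket is the component of degree
$\beta+\gamma$ of $[e,f]$, so $\beta+\gamma=0$. Consequently
$$\max_{\Pol(e)}\theta+\max_{\Pol(f)}\theta=0.$$
Adding to this the same equation for $-\theta$, we see that $\theta$ is
constant on both polytopes. They are thus reduced to points, as claimed.

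We now have roots $\beta_i$ such that $\varphi(\dot e_i)\in\fg_{\beta_i}$ and
$\varphi(\dot f_i)\in\fg_{-\beta_i}$. Therefore $\varphi$ is compatible with
the gradings through the linear map $\dot Q\to Q$ that sends $\dot\alpha_i$
to $\beta_i$. The same reasoning applied to $\varphi^{-1}$ provides an
inverse for this map, which hence is an isomorphism and carries $\dot\Phi$
onto $\Phi$. So the $\beta_i$ form a root basis of $\Phi$.

Composing $\varphi$ with elements $\overline s_j$ and with Chevalley
involutions, we can then arrange that $\beta_i=\alpha_{\tau(i)}$ for a
bijection $\tau$. We get $\varphi(\dot e_i)=c_i\,e_{\tau(i)}$ and
$\varphi(\dot f_i)=c'_i\,f_{\tau(i)}$ for some nonzero scalars. The relations
$[[\dot e_i,\dot f_i],\dot e_j]=\dot a_{i,j}\,\dot e_j$ yield
$c_ic'_i\,a_{\tau(i),\tau(j)}=\dot a_{i,j}$. The case $j=i$ shows that
$c_ic'_i=1$, and the theorem follows.
\end{proof}

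An isomorphism between two Kac--Moody algebras, or between their derived
algebras, induces an isomorphism as in Theorem~\ref{th:Isom}. This settles
the isomorphism problem.

\begin{corollary}
Two generalized Cartan matrices define isomorphic Kac--Moody algebras, or
isomorphic derived algebras, if and only if they differ by a reordering of
the indices.
\end{corollary}

\end{document}
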